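\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumitem}
\usepackage[textwidth=150mm,textheight=225mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=(\alph*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\dv}{div}

\begin{document}
\begin{center}
{\Large\bfseries Extreme solitary waves and the Stokes corner\\[2pt] in stratified water\par}
\vspace{1em}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider two-dimensional solitary gravity waves with a free surface, advancing into a stratified fluid at rest. The undisturbed density is any smooth, positive, nonincreasing function of height. Small waves are known to continue to a global family along which the horizontal relative velocity tends to zero somewhere in the fluid, but the limiting wave has not been identified. We prove the Stokes conjecture in this setting, with no restriction on the strength of the stratification. There is a connected set of solitary waves on which the crest speed takes every value between zero and the wave speed. Its closure contains an extreme wave, whose only stagnation point is a symmetric $120^\circ$ corner at the crest. Along the continuum the free surface does not overturn, the Froude number stays below $\sqrt2$, and the amplitude stays below the depth. The proof rests on one inequality, which we show to be invariant along the continuum: no particle is ever at a pressure lower than its pressure at rest. Under an explicit bound on the stratification we also show that all interior streamlines are graphs.
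\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{The Stokes conjecture}
Stokes predicted that steady gravity waves steepen until the fluid at the crest is at rest relative to the wave, and that the surface then has a corner of $120^\circ$ \cite{Stokes}. A proof must produce such a wave and determine its crest.

Both tasks have been completed for irrotational flow of constant density. Keady and Norbury found a global branch of periodic waves \cite{KN}, and Toland obtained an extreme wave as a limit along it \cite{Toland78}. Amick and Toland did the same for solitary waves \cite{AT}. The angle was determined by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Plotnikov}. Varvaruca and Weiss \cite{VW11} later studied the crest with a monotonicity formula of the type introduced in \cite{Weiss}. Their local theory has recently been sharpened in \cite{DPY,DYZ}.

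\subsection{Global bifurcation and its alternatives}
For rotational flow, global continuation usually ends with a list of alternatives; see \cite{CS,Wheeler13,CWZ} and the survey \cite{Survey}. Stagnation may appear inside the fluid, the surface may overturn, or a parameter may degenerate. Even at a stagnant crest, the local analysis allows profiles other than the corner \cite{Varvaruca,VW12}.

Progress has come from sign conditions on the vorticity. For favourable vorticity, Strauss and Wheeler bounded the slope \cite{SW}. Constantin, Strauss and Varvaruca excluded overturning when this vorticity is constant \cite{CSV}. Kozlov and Lokharu constructed extreme periodic waves on flows whose vorticity has a suitable sign \cite{KL}. Most recently, Wang obtained extreme rotating waves in an annulus with radial gravity \cite{Wang}. In all of these works the density is constant.

\subsection{Variable density: the stratified model}
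Steady flow of variable density is governed by the equation of Dubreil-Jacotin and Long \cite{DJ,Long}. Small solitary waves go back to Ter-Krikorov \cite{TK}, and large ones under a rigid lid were studied in \cite{BBT,Amick84,ATu}. With a free surface, global branches of periodic waves were constructed by Walsh \cite{Walsh}, Haziot \cite{Haziot} and Kozlov \cite{Kozlov}.

The work closest to ours is that of Chen, Walsh and Wheeler \cite{CWW}. They obtained a global curve of stratified solitary waves along which the infimum of the horizontal relative velocity tends to zero; Sinambela treated two layers \cite{Sinambela}. The theorem of \cite{CWW} does not locate the degeneration, and it does not distinguish stagnation from a vertical tangent. Its upper bound for the Froude number is lost in the limit, and no limiting wave is produced. To our knowledge, no extreme solitary wave has been constructed for any nonconstant density.

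The difficulty is that the wave itself creates vorticity, whose sign is not prescribed by the data. Moreover, buoyancy enters the linearized equation with the wrong sign for the maximum principle.

\subsection{Main results}
We treat a wave travelling into a fluid at rest, with an arbitrary smooth stable density profile. The density ratio may be large and the pycnoclines may be thin.

We construct a connected set of symmetric monotone solitary waves that begins at the critical uniform flow and contains a wave of every crest speed. None of these waves has a stagnation point. Their surface slope is bounded in terms of the density ratio alone. Their Froude number is less than $\sqrt2$ and their amplitude is less than the depth, whatever the stratification. As the crest speed tends to zero, they converge along subsequences to an extreme solitary wave with a $120^\circ$ corner.

One question is answered only in part. Every streamline descends monotonically on either side of the crest line, and the free surface is always a graph. We prove that the \emph{interior} streamlines are graphs only under the explicit condition \eqref{eq_weak}. Under that condition the curve of \cite{CWW} itself ends at an extreme wave. The other results do not use \eqref{eq_weak}.

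\subsection{Main ideas}
Our starting point is the strategy of \cite{Wang}. There, an inequality strong enough to control the slope is carried along the whole continuum by the strong maximum principle. An interior Bernoulli inequality then controls the limit. The inequalities of \cite{Wang} depend on a harmonic stream function, so they must be replaced here.
\begin{itemize}
\item \emph{An invariant Bernoulli inequality.} Let $\Pi$ be the pressure on a particle minus its pressure at rest. The vorticity is a multiple of $\Pi$. Therefore the term of bad sign in the pressure equation is quadratic in $\Pi$, and $\Pi$ is a supersolution of a homogeneous linear equation (Lemma~\ref{lem_identities}). This makes $\Pi\ge0$ invariant along the continuum. The one inequality bounds the velocity, fixes the sign of the vorticity, and prevents the surface from overturning.
\item \emph{A ground-state inequality for the flow angle.} The angle is a positive supersolution of an equation in divergence form. Picone's identity then keeps the surface away from the stagnation level at a linear rate (Lemma~\ref{lem_depth}). This rules out plateaus and horizontal crests.
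\item \emph{The flow force.} It gives the universal bound for the Froude number and prevents the waves from broadening into fronts (Section~\ref{sec_force}).
\end{itemize}

\subsection{Relation to earlier work}
Apart from standard elliptic and Fredholm theory, the only result that we import is Theorem~\ref{thm_CWW}, from \cite{CWW}. Table~\ref{tab} records the origin of the methods.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}p{.47\linewidth}p{.47\linewidth}@{}}
\toprule
Earlier work & This paper\\
\midrule
Invariant cones \cite{Toland96,Wang}; lower bounds for the pressure \cite{Spielvogel,Varvaruca,CWW} & Invariance of $\Pi\ge0$ for every stable density\\[2pt]
Hopf's lemma for the pressure, used against overturning \cite{Toland96,CSV}; Picone's identity, used for the trough depth \cite{Wang} & A linear depth bound at all small scales, and a uniform slope bound\\[2pt]
$F<\sqrt2$ for constant density \cite{Starr,KP}; absence of critical waves and of bores in unidirectional flow \cite{Wheeler15,CWW} & $F<\sqrt2$ for every stable density; both nonexistence results without unidirectionality\\[2pt]
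Weiss formula at a crest \cite{VW11,Wang} & The corner of the stratified extreme wave\\
\bottomrule
\end{tabular}
\caption{Origin of the methods.}\label{tab}
\end{table}

\subsection{Organization}
Section~\ref{sec_model} contains the equations and the main theorems. Section~\ref{sec_tools} derives the identities and their first consequences. Section~\ref{sec_crest} bounds the slope, passes to the limit and identifies the corner. Section~\ref{sec_global} proves invariance and constructs the continuum. Open questions are collected in Section~\ref{sec_open}.

\section{The model and the main results}\label{sec_model}

\subsection{The stratified model}
We use the undisturbed depth and the wave speed as units, and we move with the wave. Gravity is then $\lambda=F^{-2}$, where $F$ is the Froude number.

\emph{Standing assumption.} The undisturbed density satisfies
\begin{equation}\label{eq_standing}
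\rho\in C^\infty([0,1]),\qquad\rho>0,\qquad\rho'\le0 .
\end{equation}
We write $\sigma=-\rho'/\rho\ge0$ and $K=\rho(0)/\rho(1)$.

The fluid occupies $\Omega=\{0<y<1+\eta(x)\}$, with free surface $\Gamma$ and outer normal $n$. Let $Y(x,y)$ be the undisturbed height of the streamline through $(x,y)$. The velocity is $\bu=(u,v)=(Y_y,-Y_x)$ and the density is $\rho(Y)$. Inside the fluid, $\rho$, $\sigma$ and their derivatives are always evaluated at $Y$. Put
\[
\zeta=y-Y,\qquad q=|\nabla Y|,\qquad P=\tfrac12(1-q^2)-\lambda\zeta,\qquad\Pi=\rho P .
\]
The problem is
\begin{equation}\label{eq_model}
\left\{
\begin{aligned}
&\Delta Y+\sigma P=0&&\text{in }\Omega,\\
&Y=0&&\text{on }y=0,\\
&Y=1,\quad P=0&&\text{on }\Gamma,\\
&\eta\to0,\quad\zeta\to0&&\text{as }|x|\to\infty .
\end{aligned}\right.
\end{equation}
To see the connection with the Euler equations, note that
\[
(\bu\cdot\nabla)\bu=\tfrac12\nabla q^2-\Delta Y\,\nabla Y,\qquad
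\rho^{-1}\nabla\Pi=-\tfrac12\nabla q^2-\lambda\nabla\zeta-\sigma P\,\nabla Y .
\]
Hence \eqref{eq_model} gives
\begin{equation}\label{eq_euler}
(\bu\cdot\nabla)\bu+\rho^{-1}\nabla\Pi+\lambda\nabla\zeta=0 .
\end{equation}
This is the steady Euler equation $\rho(\bu\cdot\nabla)\bu+\nabla p=-\lambda\rho e_2$ with pressure
\[
p=\bar p(Y)+\Pi,\qquad\bar p(Y)=\lambda\int_Y^1\rho .
\]
The pressure vanishes on $\Gamma$, and $\bar p(Y)$ is the pressure of the same particle in the fluid at rest.

The critical value of $\lambda$ is
\[
\lambda_c=\min_{\phi(0)=0}\ \frac{\int_0^1\rho\,\phi'^2}{\rho(1)\phi(1)^2-\int_0^1\rho'\phi^2},
\]
and $\lambda_c^{-1/2}$ is the Froude number of the fastest linear long wave. A nonnegative minimizer $\Phi$ satisfies
\begin{equation}\label{eq_Phi}
(\rho\Phi')'=\lambda_c\rho'\Phi,\qquad\Phi(0)=0,\qquad\Phi'(1)=\lambda_c\Phi(1).
\end{equation}
Integrating from $1$ shows that $\Phi'\ge0$. Hence $\Phi(1)>0$, and then $\Phi'>0$ on $[0,1]$. The function $M=\rho(\Phi'-\lambda_c\Phi)$ satisfies
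\begin{equation}\label{eq_M}
M(1)=0,\qquad M'=-\lambda_c\rho\Phi'<0,\qquad(M'/\rho)'+\lambda_c\sigma M/\rho=0 .
\end{equation}

\begin{definition}[Solitary waves]\label{def_wave}
Write $a=\eta(0)$ and $X_c=(0,1+a)$. A \emph{solitary wave} is a solution $(Y,\eta,\lambda)$ of \eqref{eq_model}, with $\lambda>0$, that has the following properties.
\begin{enumerate}
\item[(S1)] $\eta$ is even and Lipschitz, $\eta>-1$, and $Y\in C^1(\overline\Omega)$ is even in $x$ with $0\le Y\le1$.
\item[(S2)] $\Gamma$ and $Y$ are smooth away from $X_c$, and $Y_y>0$ on $\Gamma\setminus\{X_c\}$.
\item[(S3)] All derivatives of $\eta$ and $\zeta$ tend to zero as $|x|\to\infty$.
\end{enumerate}
Its \emph{crest speed} is $\mu=Y_y(X_c)$, so that $2\lambda a=1-\mu^2$. The wave is \emph{regular} if $\mu>0$ and it is smooth at $X_c$ as well. It is \emph{extreme} if $\mu=0$.

A regular or extreme wave is \emph{admissible} if $\zeta\not\equiv0$, $\lambda\le\lambda_c$, and
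\begin{equation}\label{eq_N}
Y_x\ge0\ \text{ in }\Omega\cap\{x>0\},\qquad P\ge0\ \text{ in }\Omega .
\end{equation}
The set of regular admissible waves is denoted by $\cN$.
\end{definition}

We call $P\ge0$, that is $q^2\le1-2\lambda\zeta$, the \emph{Bernoulli inequality}. It is not a hypothesis on the data: Theorem~\ref{thm_B} constructs waves that satisfy it. Waves are compared through $\lambda$, $\eta$ and the flattened unknown
\begin{equation}\label{eq_flat}
w(x,s)=Y\big(x,(1+\eta(x))s\big)-s,\qquad(x,s)\in\Sigma=\R\times(0,1).
\end{equation}
Connectedness refers to the uniform $C^{2+1/2}$ norms of $w$ and $\eta$.

\subsection{Principal conclusions}
Only \eqref{eq_standing} is assumed, except in Theorem~\ref{thm_D}.

\begin{theorem}[A priori bounds]\label{thm_A}
For every admissible wave:
\begin{enumerate}
\item $\eta'<0$ for $x>0$, $Y_x>0$ in $\Omega\cap\{x>0\}$, and $P>0$ in $\Omega$;
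\item $\nabla Y\ne0$ in $\overline\Omega\setminus\{X_c\}$;
\item $\lambda_c^{-1}<F^2<1+a<2$.
\end{enumerate}
Moreover, $|\eta'|\le L$ for every wave in $\cN$, where $L$ depends only on $K$.
\end{theorem}
\noindent\emph{Source.} Lemma~\ref{lem_strict} and Propositions~\ref{prop_froude} and~\ref{prop_slope}.

\begin{theorem}[Global continuum]\label{thm_B}
There is a connected set $\cC\subset\cN$ whose closure contains the uniform flow $Y=y$ at $\lambda=\lambda_c$, and on which the crest speed takes every value in $(0,1)$.
\end{theorem}
\noindent\emph{Source.} Section~\ref{sec_cont}. The main inputs are Propositions~\ref{prop_limit} and~\ref{prop_invariant}.

\begin{theorem}[The stratified Stokes corner]\label{thm_C}
Every sequence in $\cN$ whose crest speeds tend to zero has a subsequence along which $(w,\eta,\lambda)$ converges uniformly to an admissible extreme wave. In particular, an extreme solitary wave exists. Each such limit has amplitude $a=F^2/2$, its only stagnation point is the crest, and
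\[
\lim_{x\to0^\pm}\eta'(x)=\mp\frac1{\sqrt3}.
\]
Let $r$ be the distance to $X_c$ and $\varphi$ the angle from the downward vertical. Then
\[
1-Y=\tfrac23\sqrt\lambda\;r^{3/2}\cos\tfrac{3\varphi}2+o(r^{3/2})\qquad\text{as }r\to0 .
\]
\end{theorem}
\noindent\emph{Source.} Propositions~\ref{prop_limit} and~\ref{prop_corner}. Theorem~\ref{thm_B} supplies the sequence.

\begin{theorem}[Unidirectional flow]\label{thm_D}
Suppose in addition that
\begin{equation}\label{eq_weak}
7\sigma+|\sigma'|\le2\quad\text{on }[0,1].
\end{equation}
Then $u>(\frac12-\lambda\zeta)^2$ in $\overline\Omega$ for every wave of $\cC$. The extreme waves obtained from $\cC$ satisfy $u>0$ away from the crest. The crest speed tends to zero along the global curve of \cite{CWW}, so Theorem~\ref{thm_C} describes the end of that curve.
\end{theorem}
\noindent\emph{Source.} Section~\ref{sec_uni}.

\section{Identities, comparison principles and the Bernoulli inequality}\label{sec_tools}

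\subsection{The pressure and the flow angle}
Where $q>0$, define the flow angle locally by $\nabla Y=q(\sin\vartheta,\cos\vartheta)$. We take $|\vartheta|<\pi/2$ where $Y_y>0$, and $0<\vartheta<\pi$ where $Y_x>0$. On the surface, $\eta'=-\tan\vartheta$ and $n=(\sin\vartheta,\cos\vartheta)$.

\begin{lemma}[Three equations]\label{lem_identities}
Every solitary wave satisfies
\begin{gather}
\mathcal M\Pi:=\dv(\rho^{-1}\nabla\Pi)+\rho^{-1}\sigma\big(\lambda-\tfrac12\sigma P\big)\Pi\le0,\label{eq_Pi}\\
\mathcal LY_x=0,\qquad\mathcal L:=\Delta-\sigma\nabla Y\cdot\nabla+\sigma'P+\lambda\sigma,\label{eq_L}
\end{gather}
and, where $q>0$,
\begin{equation}\label{eq_theta}
\dv(\rho q^2\nabla\vartheta)=\lambda\rho'q\sin\vartheta\ \text{ in }\Omega,\qquad q^2\partial_n\vartheta=\lambda\sin\vartheta\ \text{ on }\Gamma .
\end{equation}
\end{lemma}
\begin{proof}
We have $\dv((\bu\cdot\nabla)\bu)=-2\det D^2Y$ and $\Delta\zeta=\sigma P$. The divergence of \eqref{eq_euler} is therefore
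\[
\dv(\rho^{-1}\nabla\Pi)=2\det D^2Y-\lambda\sigma P .
\]
Since $2\det D^2Y\le\frac12(\Delta Y)^2=\frac12\sigma^2P^2$, we get \eqref{eq_Pi}. Differentiating \eqref{eq_model} in $x$ gives \eqref{eq_L}.

Next, $q^2\nabla\vartheta=Y_y\nabla Y_x-Y_x\nabla Y_y=(-\bu\cdot\nabla v,\ \bu\cdot\nabla u)$. By the Euler equation,
\[
\rho q^2\nabla\vartheta=(p_y+\lambda\rho,\,-p_x).
\]
The divergence of this field is $\lambda\rho'Y_x$. Its normal component on $\Gamma$ is $\lambda\rho\sin\vartheta$, because $p$ is constant there.
\end{proof}

The zeroth-order coefficient of $\mathcal M$ has no sign. This does not affect the strong maximum principle or Hopf's lemma for a supersolution that is already known to be nonnegative.

\subsection{Comparison near the uniform flow}
In this subsection the wave is regular. Let $G=\Omega\cap\{x_1<x<x_2\}$, where $-\infty\le x_1<x_2\le\infty$, and suppose that $Y_y>0$ on $\overline G$. With $m=\sin\vartheta/\vartheta$, put
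\[
\mathcal A\psi=\dv(\rho q^2\nabla\psi)-\lambda\rho'qm\psi,\qquad\mathcal R\psi=q^2\partial_n\psi-\lambda m\psi .
\]
Then $\mathcal A\vartheta=0$ in $G$, $\mathcal R\vartheta=0$ on the surface, and $\vartheta=0$ on the bed.

\begin{lemma}[Comparison]\label{lem_comparison}
Let $\psi\in C^2(\overline G)$ with $\inf\psi>0$.
\begin{enumerate}
\item If $\mathcal M\psi<0$ in $G$ and $\Pi\ge0$ on $\partial G$, then $\Pi\ge0$ in $G$.
\item Suppose $\mathcal A\psi<0$ in $G$ and $\mathcal R\psi>0$ on $\Gamma\cap\overline G$. If $\vartheta\ge0$ on the vertical sides of $G$, then $\vartheta\ge0$ in $G$. The same holds for $-\vartheta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be $\Pi/\psi$ or $\pm\vartheta/\psi$. It tends to zero at infinity, so a negative infimum would be attained. At an interior negative minimum we would have $\mathcal M(f\psi)>0$, respectively $\mathcal A(f\psi)>0$, which is false. In case (b), at a negative minimum on the surface we would have $\mathcal R(f\psi)=q^2\psi\,\partial_nf+f\mathcal R\psi<0$, which is also false.
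\end{proof}

\begin{lemma}[Barriers]\label{lem_barrier}
\leavevmode
\begin{enumerate}
\item There is $\delta_0>0$ such that a barrier for Lemma~\ref{lem_comparison}(a) exists whenever $\lambda\le\lambda_c$ and $\|\zeta\|_{C^2(G)}\le\delta_0$.
\item Let $\lambda_1<\lambda_c$. There is $\phi>0$ on $[0,1]$ with
\begin{equation}\label{eq_phi}
(\rho\phi')'-\lambda\rho'\phi<0,\qquad\phi'(1)>\lambda\phi(1)\qquad\text{for all }0<\lambda\le\lambda_1 .
\end{equation}
There is also $\delta_1>0$ such that $\phi(Y)$ is a barrier for Lemma~\ref{lem_comparison}(b) whenever $\lambda\le\lambda_1$ and $\|\zeta\|_{C^2(G)}\le\delta_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Solve $(\chi'/\rho)'+\lambda_c\sigma\chi/\rho=-\varepsilon$ with $\chi(1)=\varepsilon$ and $\chi'(1)=M'(1)$. By \eqref{eq_M}, $\chi\to M$ in $C^1$ as $\varepsilon\to0$. Fix $\varepsilon>0$ so small that $\chi'<0$; then $\chi\ge\varepsilon$. Since $\sigma\chi\ge0$ and $\lambda\le\lambda_c$, we have $\mathcal M\chi(Y)\le-\varepsilon+O(\delta_0)$.

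(b) Solve $(\rho\phi')'-\lambda_c\rho'\phi=-\varepsilon$ with $\phi(0)=\varepsilon$ and $\phi'(0)=\Phi'(0)$. Then $\phi\to\Phi$ in $C^1$ as $\varepsilon\to0$. For small $\varepsilon$ we get $\phi'>0$, $\phi\ge\varepsilon$ and $\phi'(1)>\lambda_1\phi(1)$. Also
\[
(\rho\phi')'-\lambda\rho'\phi=-\varepsilon+(\lambda_c-\lambda)\rho'\phi\le-\varepsilon .
\]
Finally, $\mathcal A\phi(Y)$ and $\mathcal R\phi(Y)$ differ by $O(\delta_1)$ from $(\rho\phi')'-\lambda\rho'\phi$ and $\phi'(1)-\lambda\phi(1)$, respectively.
\end{proof}

\subsection{Strict inequalities}
Let $d$ be the depth below the stagnation level, and let $D$ be its value on the surface:
\[
d=1+\frac1{2\lambda}-y,\qquad D(x)=\frac1{2\lambda}-\eta(x).
\]
Then
\begin{equation}\label{eq_Pd}
P=\lambda d-\lambda(1-Y)-\tfrac12q^2,\qquad\text{and}\qquad q^2=2\lambda D\ \text{ on }\Gamma .
\end{equation}

\begin{lemma}[Closed conditions imply strict ones]\label{lem_strict}
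An admissible wave has the following properties. For an extreme wave, the point $X_c$ is excluded from (b) and (d).
\begin{enumerate}
\item $0\le\zeta\le\eta$, $q\le1$, $q^2\le2\lambda d$, $P\le\lambda d$ and $\Delta Y\le0$.
\item $Y_x>0$ in $\overline\Omega\cap\{x>0,\ y>0\}$, and $Y_{xy}>0$ on the bed for $x>0$.
\item $Y(0,\cdot)$ is strictly concave, and $Y_y>\mu$ on the crest line below $X_c$. Moreover $0<Y<1$ in $\Omega$, and $1/(1+a)\le Y_y<1$ on the bed.
\item $\Pi>0$ in $\overline\Omega\setminus\Gamma$, and $\partial_n\Pi<0$ on $\Gamma$.
\item Along the surface, $u$ increases for $x>0$, and $u\ge q^2/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $x>0$ we have $\eta'=-Y_x/Y_y\le0$, so $\eta\ge0$. If $y<1$, then $Y(x,y)$ increases to $y$ as $x\to\infty$. If $y\ge1$, then $Y\le1\le y$. Thus $\zeta\ge0$, and $P\ge0$ gives $q\le1$. Hence $\zeta_y\ge0$ and $\zeta\le\eta$. The remaining claims follow from \eqref{eq_Pd} and \eqref{eq_model}.

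(b) Since $\zeta\not\equiv0$ decays, $Y_x\not\equiv0$. By \eqref{eq_L} and the strong maximum principle, $Y_x>0$ in $\Omega\cap\{x>0\}$. Hopf's lemma gives $Y_{xy}>0$ on the bed for $x>0$, and $Y_{xx}>0$ on the open crest line. Suppose that $Y_x=0$ at a surface point with $x>0$. Near that point $\vartheta$ is a positive supersolution in the fluid, by \eqref{eq_theta}, and it vanishes at the point. Hopf's lemma gives $\partial_n\vartheta<0$ there, while \eqref{eq_theta} gives $\partial_n\vartheta=0$.

(c) On the crest line $Y_{yy}=\Delta Y-Y_{xx}<0$. This gives the first two claims, and also $Y(x,y)\ge Y(0,y)\ge y/(1+a)$. Together with (b) and $Y\le1$, it gives $0<Y<1$. On the bed, $Y_y\ge1/(1+a)$, and $Y_y$ increases strictly to $1$ for $x>0$.

(d) On the bed $\Pi=\frac12\rho(0)(1-Y_y^2)>0$. Apply the strong maximum principle and Hopf's lemma to \eqref{eq_Pi}.

(e) On $\Gamma$ we have $\zeta_x=v=\bu\cdot\nabla y$ and $\Pi_x=\partial_n\Pi\,\sin\vartheta$. The first component of \eqref{eq_euler} gives
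\[
\bu\cdot\nabla(u+\lambda y)=-\rho^{-1}\partial_n\Pi\,\sin\vartheta>0\qquad(x>0).
\]
So $u+\lambda\eta$ increases along the surface, and therefore so does $u$. Furthermore,
\[
u+\lambda\eta\ge\mu+\lambda a=\mu+\tfrac12(1-\mu^2)\ge\tfrac12,
\]
and $\frac12-\lambda\eta=q^2/2$.
\end{proof}

\subsection{The flow force and the Froude number}\label{sec_force}

\begin{lemma}[Flow-force identity]
For every solitary wave and every $x$,
\begin{equation}\label{eq_force}
\int_0^{1+\eta(x)}\rho\,\big(\zeta_y^2-\zeta_x^2-2\lambda\zeta\zeta_y\big)\,dy=0 .
\end{equation}
\end{lemma}
\begin{proof}
The horizontal momentum equation and the boundary conditions show that $\int(p+\rho u^2)\,dy$ does not depend on $x$. Its value at infinity is $\int_0^1(\bar p+\rho)=\int(\bar p(Y)+\rho)u\,dy$. Since $1-u=\zeta_y$, integration by parts gives $\int\bar p(Y)(1-u)\,dy=\lambda\int\rho u\zeta\,dy$. Therefore
\[
0=\int\rho\,\big(\lambda u\zeta+P+u^2-u\big)\,dy=\frac12\int\rho\,\big((1-u)^2-v^2-2\lambda\zeta(1-u)\big)\,dy .\qedhere
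\]
\end{proof}

\begin{proposition}[Bounds for the Froude number]\label{prop_froude}
Every admissible wave satisfies $\lambda<\lambda_c$ and $F^2<1+a<2$. In particular, $\lambda>\frac12$.
\end{proposition}
\begin{proof}
\emph{Upper bound.} On the crest line put
\[
I(y)=\int_0^y\zeta_y^2-\lambda\zeta(y)^2\ \ge\ \zeta(y)^2\Big(\frac1y-\lambda\Big),
\]
where we used the Cauchy--Schwarz inequality. The inequality is strict for $y>0$, because $\zeta(0,\cdot)$ is strictly convex. At $x=0$, identity \eqref{eq_force} becomes
\[
\rho(1)I(1+a)+\int_0^{1+a}|\rho'|\,Y_y\,I\,dy=0 .
\]
If $\lambda(1+a)\le1$, the left side is positive. Hence $F^2<1+a$. Since $2a\le F^2$, it follows that $a<1$.

\emph{Lower bound.} Suppose that $\lambda=\lambda_c$. Multiply the second component of \eqref{eq_euler} by $\rho\,\Phi(Y)$ and integrate over a vertical section with $x>0$. Using $\Phi(0)=0$ and $\Pi|_\Gamma=0$, we find
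\[
\frac d{dx}\int\rho\Phi\,uv\,dy=\int\big(\Phi'u\,\Pi-\lambda\rho\Phi\,(1-u)\big)\,dy .
\]
By \eqref{eq_M},
\[
-\lambda\int\rho\Phi'u\,\zeta\,dy=\int\zeta\,\partial_yM(Y)\,dy=-\int\rho(\Phi'-\lambda\Phi)(1-u)\,dy .
\]
Since $q\le1$, we have $u(1-q^2)\le1-u^2$. Thus
\[
\frac d{dx}\int\rho\Phi\,uv\,dy=\int\rho\Phi'\Big(\frac u2(1-q^2)-(1-u)\Big)dy\le-\frac12\int\rho\Phi'(1-u)^2\,dy .
\]
The differentiated quantity vanishes at $x=0$ and at infinity. So $u\equiv1$ and $\zeta\equiv0$, a contradiction.
\end{proof}

\begin{lemma}[No conjugate flow]\label{lem_conjugate}
Let $Y=Y(y)$ and a constant $\eta$ solve the first three lines of \eqref{eq_model}. If $Y_y\le1$ and \eqref{eq_force} holds, then $\zeta\equiv0$ and $\eta=0$.
\end{lemma}
\begin{proof}
Here $\Pi=\rho(\zeta_y-\frac12\zeta_y^2-\lambda\zeta)$, and \eqref{eq_euler} reduces to $\Pi_y=-\lambda\rho\zeta_y$. Multiplying by $\zeta$ and integrating by parts, we get
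\[
\int\rho\,\big(\zeta_y^2-\tfrac12\zeta_y^3-2\lambda\zeta\zeta_y\big)\,dy=0 .
\]
Comparison with \eqref{eq_force} leaves $\int\rho\,\zeta_y^3\,dy=0$. Since $\zeta_y\ge0$, the claim follows.
\end{proof}

\section{The slope bound, limits of regular waves and the crest shape}\label{sec_crest}

\subsection{A ground-state inequality and the slope}

\begin{lemma}[Two-sided depth bound]\label{lem_depth}
Put $c_1=(4\pi^3K)^{-1/2}e^{-2\pi K}$. Every wave in $\cN$ satisfies
\begin{equation}\label{eq_depth}
c_1\min\{|x|,1\}\le D(x)\le D(0)+\tfrac32|x| .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Lower bound.} Let $f$ be Lipschitz, with compact support in $\overline\Omega\cap\{x>0,\ y>0\}$. On this set $\vartheta\in(0,\pi)$ is smooth, by Lemma~\ref{lem_strict}(b). Multiply \eqref{eq_theta} by $f^2/\vartheta$ and integrate. Since $\rho'\le0$ and $\nabla\vartheta\cdot\nabla(f^2/\vartheta)\le|\nabla f|^2$,
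\[
\lambda\rho(1)\int_\Gamma\frac{\sin\vartheta}\vartheta\,f^2\,ds\le\int_\Omega\rho q^2|\nabla f|^2 .
\]
On $\Gamma$ we have $\vartheta<\pi/2$, and in $\Omega$ we have $q^2\le2\lambda d$. Hence
\begin{equation}\label{eq_picone}
\frac1\pi\int_\Gamma f^2\,ds\le K\int_\Omega d\,|\nabla f|^2 .
\end{equation}

Let $0<r\le1$ and $\varepsilon=(4\pi^3K)^{-1/2}$. We may assume that $\ell=\log(\varepsilon r/D(r))$ is positive. Take $f=\xi(x)\omega(d)$, where
\[
\xi(x)=|\sin(2\pi x/r)|\,\mathbf 1_{[r/2,\,r]}(x),\qquad\omega(t)=\min\big\{1,\ \ell^{-1}\log^+(\varepsilon r/t)\big\}.
\]
The support of $f$ avoids the bed, because $d>1$ there. Since $D$ increases for $x>0$, we have $f=\xi$ on $\Gamma$. Also
\[
\int\xi^2=\frac r4,\qquad\int\xi'^2=\frac{\pi^2}r,\qquad\int_0^\infty t\,\omega'^2\,dt=\frac1\ell,\qquad\int_0^\infty t\,\omega^2\,dt\le\frac{\varepsilon^2r^2}2 .
\]
So \eqref{eq_picone} gives $\frac1{4\pi}\le\frac K{4\ell}+\frac1{8\pi}$, that is, $\ell\le2\pi K$. This is $D(r)\ge c_1r$. For $r>1$, use the monotonicity of $D$.

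\emph{Upper bound.} Fix $x_0>0$ and integrate $\Delta Y\le0$ over the cap $\Omega\cap\{y>1+\eta(x_0)\}$. On its base, $Y_y\le\sqrt{2\lambda D(x_0)}$. On its top, $\partial_nY=\sqrt{2\lambda D}$ and $ds\ge|D'|\,dx$. Therefore
\[
\tfrac23\big(D(x_0)^{3/2}-D(0)^{3/2}\big)\le x_0\,D(x_0)^{1/2}.
\]
The left side is at least $\frac23D(x_0)^{1/2}\big(D(x_0)-D(0)\big)$.
\end{proof}

\begin{proposition}[Slope bound]\label{prop_slope}
Every wave in $\cN$ satisfies $u\ge\frac1{10}\sqrt{c_1}\,q$ on $\Gamma$. In particular, $|\eta'|\le L:=10/\sqrt{c_1}$.
\end{proposition}
\begin{proof}
We regard the surface values of $u$ and $q$ as functions of $x$. For $x\ge1$, Lemma~\ref{lem_strict}(e) gives $u/q\ge q/2$, and $q^2=2\lambda D\ge c_1$.

Let $0<x\le1$. By \eqref{eq_depth}, the surface above $[0,x]$ has length at most $\frac52x$. Both $u$ and $q$ increase along it, and $u\,ds=q\,dx$. Hence
\[
\tfrac52x\,u(x)\ge\int_0^xq\ge\tfrac x2\,q(x/2).
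\]
By \eqref{eq_depth} again, $D(x)\le(1+3/c_1)D(x/2)\le4D(x/2)/c_1$. So $q(x/2)\ge\frac12\sqrt{c_1}\,q(x)$.
\end{proof}

\subsection{Uniform estimates}

\begin{proposition}[Scale-invariant regularity]\label{prop_reg}
For each $k\ge1$ there is $C_k$, depending only on $\rho$, such that every wave in $\cN$ satisfies
\begin{equation}\label{eq_reg}
|\nabla^kY|\le C_k\,d^{3/2-k},\qquad|\eta^{(k)}|\le C_k\,D^{1-k}.
\end{equation}
\end{proposition}
\begin{proof}
All constants below depend only on $\rho$. Recall that $\frac12<\lambda<\lambda_c$, so $d<2$. Integrating $q^2\le2\lambda d$ vertically gives $1-Y\le Cd^{3/2}$.

Fix $X_0\in\overline\Omega$. Put $r=d(X_0)$ and $V(X)=r^{-3/2}\big(1-Y(X_0+rX)\big)$. In the rescaled fluid within $B_{1/4}$, the functions $V$ and $\tilde q=|\nabla V|$ are bounded. By \eqref{eq_Pd},
\begin{equation}\label{eq_V}
\Delta V=r^{3/2}\,\sigma(1-r^{3/2}V)\,\big(\lambda(1-X_2)-\lambda r^{1/2}V-\tfrac12\tilde q^2\big).
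\end{equation}
At any fixed distance from the rescaled surface, interior estimates and Dirichlet estimates on the flat bed bound all derivatives of $V$. It remains to treat a fixed neighbourhood of a point $X_0\in\Gamma$.

\emph{Step 1: a lower bound for the speed.} The rescaled surface is a graph with Lipschitz constant $L$. By Proposition~\ref{prop_slope}, $-V_{X_2}\ge c>0$ on its part in $B_{1/4}$.

Let $N$ be the Newtonian potential of the restriction of $\Delta V$ to the fluid in $B_{1/4}$. It is bounded in $C^{1+1/2}(B_{1/4})$, so $|\nabla N-\nabla N(0)|\le c/4$ in some fixed ball $B_{r_1}$. The function
\[
H=-V_{X_2}+N_{X_2}-N_{X_2}(0)
\]
is bounded and harmonic in the fluid, and $H\ge3c/4$ on the surface in $B_{r_1}$. The vertical ray above the origin lies outside the fluid. Hence the harmonic measure of the fluid part of $\partial B_{r_1}$, seen from $X$, is at most $C(|X|/r_1)^{1/2}$. It follows that $H\ge c/2$, and so $-V_{X_2}\ge c/4$, in the fluid part of a smaller fixed ball.

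\emph{Step 2: bootstrap.} In this ball \eqref{eq_theta} becomes
\[
\dv(\rho\tilde q^2\nabla\vartheta)=r^{3/2}\lambda\rho'\tilde q\sin\vartheta,\qquad\tilde q^2\partial_n\vartheta=\lambda\sin\vartheta .
\]
This is a uniformly elliptic conormal problem with bounded data in a Lipschitz domain, and $|\vartheta|<\pi/2$. The De Giorgi--Nash estimate for conormal problems \cite{Lieberman} bounds $\vartheta$ in $C^\beta$ up to the surface, for some $\beta\in(0,1)$.

Suppose that $\vartheta$ is bounded in $C^{j+\beta}$. Since $\eta'=-\tan\vartheta$ and $|\eta'|\le L$, the surface is bounded in $C^{j+1+\beta}$. Dirichlet estimates for \eqref{eq_V} then bound $V$ in $C^{j+1+\beta}$ \cite{GT}. The Schauder estimate for the conormal problem in turn bounds $\vartheta$ in $C^{j+1+\beta}$. Each step shrinks the ball by a fixed factor. Induction on $j$ and scaling back give \eqref{eq_reg}.
\end{proof}

\subsection{Limits of regular waves}

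\begin{proposition}[Compactness]\label{prop_limit}
Every sequence in $\cN$ has a subsequence along which $\lambda_n\to\lambda$, $\mu_n\to\mu\in[0,1]$ and $(w_n,\eta_n)\to(w,\eta)$ uniformly. If $\mu>0$, all derivatives also converge uniformly. Moreover:
\begin{enumerate}
\item if $0<\mu<1$, the limit belongs to $\cN$;
\item if $\mu=1$, the limit is the uniform flow and $\lambda=\lambda_c$;
\item if $\mu=0$, the limit is an admissible extreme wave that satisfies \eqref{eq_depth} and \eqref{eq_reg}.
\end{enumerate}
\end{proposition}
\begin{proof}
The numbers $\lambda_n$ lie in $[\frac12,\lambda_c]$, and $w_n$ and $\eta_n$ are bounded and uniformly Lipschitz. So a subsequence converges locally uniformly. In $\Omega_n$,
\[
d\ge D_n(x)\ge\max\big\{\mu_n^2/(2\lambda_n),\ c_1\min\{|x|,1\}\big\}.
\]
By \eqref{eq_reg}, the surfaces and the functions $Y_n$ converge smoothly on compact sets that avoid the limiting crest, and on all compact sets if $\mu>0$. The limit solves the first three lines of \eqref{eq_model}. It inherits \eqref{eq_N}, \eqref{eq_force}, \eqref{eq_depth}, \eqref{eq_reg}, the bounds of Lemma~\ref{lem_strict}(a), and the inequality $u\ge q^2/2$ on the surface. Also $2\lambda\eta(0)=1-\mu^2$. If $\mu=0$, then $q^2\le2\lambda d$ shows that $Y\in C^1(\overline\Omega)$ and $\nabla Y(X_c)=0$.

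\emph{Decay.} For $x>0$, the limits $\eta$ and $Y$ are monotone in $x$. Their derivatives are bounded for $x\ge1$. Hence their translates converge smoothly, as $x\to\infty$, to a solution that does not depend on $x$. This solution satisfies $Y_y\le1$ and \eqref{eq_force}, so it is the uniform flow by Lemma~\ref{lem_conjugate}. Thus $\eta(x)\to0$.

For $|x|\ge R$ we have $|w_n|\le\eta_n(x)\le\eta_n(R)$, by Lemma~\ref{lem_strict}(a). So the decay is uniform in $n$. By interpolation with \eqref{eq_reg}, the same is true of all derivatives. This proves the convergence statements, and also (a) and (c).

If $\mu=1$, then $\eta\equiv0$ and $\zeta\equiv0$. Suppose that $\lambda<\lambda_c$. For large $n$, Lemma~\ref{lem_barrier}(b) applies in $G=\Omega_n\cap\{x>0\}$, and Lemma~\ref{lem_comparison}(b) gives $\pm\vartheta_n\ge0$. This contradicts Lemma~\ref{lem_strict}(b).
\end{proof}

\subsection{The Weiss formula and the Stokes corner}

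\begin{proposition}[The corner]\label{prop_corner}
The extreme waves of Proposition~\ref{prop_limit}(c) have the asymptotics stated in Theorem~\ref{thm_C}.
\end{proposition}
\begin{proof}
Use the coordinates $X=(x,d)$, which are centred at the crest, and put $U=1-Y$. Then
\[
\Delta U=g:=\sigma P=O(|X|),\qquad|\nabla U|=O(|X|^{1/2}),\qquad U=O(|X|^{3/2}).
\]
On $\Gamma$ we have $U=0$ and $|\nabla U|^2=2\lambda d$.

\emph{Step 1: the Weiss formula.} Write $\Omega_r=\Omega\cap B_r$ and $S_r=\Omega\cap\partial B_r$ for small $r$, and let
\[
W(r)=r^{-3}\int_{\Omega_r}\big(|\nabla U|^2+2\lambda d\big)-\tfrac32r^{-4}\int_{S_r}U^2 .
\]
This function is bounded. The field $(|\nabla U|^2+2\lambda d)X-2(X\cdot\nabla U)\nabla U$ has divergence $6\lambda d-2g\,X\cdot\nabla U$, and it has no flux through $\Gamma$. Hence, with $\partial_r$ the radial derivative,
\[
r\int_{S_r}\big(|\nabla U|^2+2\lambda d-2(\partial_rU)^2\big)=\int_{\Omega_r}\big(6\lambda d-2g\,X\cdot\nabla U\big).
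\]
Also $\int_{\Omega_r}|\nabla U|^2=\int_{S_r}U\partial_rU-\int_{\Omega_r}gU$. These two identities give
\[
W'(r)=2r^{-3}\int_{S_r}\Big(\partial_rU-\frac{3U}{2r}\Big)^2+r^{-4}\int_{\Omega_r}g\,(3U-2X\cdot\nabla U).
\]
The last term is $O(r^{1/2})$. Therefore, for a small $r_0$,
\begin{equation}\label{eq_homog}
\int_{\Omega_{r_0}}|X|^{-5}\big(X\cdot\nabla U-\tfrac32U\big)^2<\infty .
\end{equation}

\emph{Step 2: blow-up.} By \eqref{eq_depth}, $c_1|x|\le D(x)\le\frac32|x|$ near $0$. By \eqref{eq_reg}, every sequence $r_j\to0$ has a subsequence along which
\[
D(r_jx)/r_j\to D_0(x),\qquad r_j^{-3/2}U(r_jX)\to U_0(X),
\]
smoothly away from the origin and up to the boundary. The limit $U_0$ is even in $x$, nonnegative and harmonic in $\{d>D_0(x)\}$. On the boundary, $U_0=0$ and $|\nabla U_0|^2=2\lambda d>0$ for $x\ne0$. By \eqref{eq_homog}, $X\cdot\nabla U_0=\frac32U_0$.

\emph{Step 3: classification.} On the boundary $X\cdot\nabla U_0=0$, so $X$ is tangent to it. The limit domain is therefore a sector $|\varphi|<\varphi_0<\pi/2$, and $U_0=A|X|^{3/2}\cos\frac{3\varphi}2$ with $A>0$. The Dirichlet condition forces $\varphi_0=\pi/3$. The Bernoulli condition then gives $\frac94A^2=\lambda$.

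The limit does not depend on the subsequence, so the whole family of rescalings converges. Convergence of the first derivative of $D(rx)/r$ at $x=\pm1$ gives the limits of $\eta'$.
\end{proof}

\section{Invariance of the Bernoulli inequality and the global theorem}\label{sec_global}

\subsection{The functional setting and small waves}
Fix $\alpha=\frac12$. Let $C_0^{k+\alpha}$ be the space of bounded $C^{k+\alpha}$ functions that are even in $x$ and whose norm on $\{|x|>R\}$ tends to zero as $R\to\infty$. Put
\[
\mathcal X=\{(w,\eta)\in C_0^{2+\alpha}(\overline\Sigma)\times C_0^{2+\alpha}(\R):w=0\text{ on }\partial\Sigma\},\qquad\mathcal Z=C_0^\alpha(\overline\Sigma)\times C_0^{1+\alpha}(\R).
\]
A point $z=(w,\eta,\lambda)$ with $\eta>-1$ determines $Y$ through \eqref{eq_flat}. Let $\mathcal U\subset\mathcal X\times\R$ be the open set on which $0<\lambda<\lambda_c$, $\eta>-1$, $0<Y<1$ in $\Omega$, and $Y_y>0$ on the bed and on the surface. Define
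\[
\cF:\mathcal U\to\mathcal Z,\qquad\cF(z)=\big(\Delta Y+\sigma P,\ P|_\Gamma\big),
\]
with both components written in the variables $(x,s)$. This map is smooth. The bootstrap in the proof of Proposition~\ref{prop_reg}, followed by interpolation, shows that its zeros are regular solitary waves. By Lemma~\ref{lem_strict} and Proposition~\ref{prop_froude}, $\cN\subset\cF^{-1}(0)$.

\begin{lemma}[Fredholm property]\label{lem_fredholm}
At every zero of $\cF$, the derivative with respect to $(w,\eta)$ is Fredholm of index zero.
\end{lemma}
\begin{proof}
As in \cite{EEW}, we pass to the Eulerian variation $\dot Y=\dot w-s\,Y_y\dot\eta$. On the surface $\dot Y=-Y_y\dot\eta$. So $(\dot w,\dot\eta)\mapsto\dot Y$ is an isomorphism from $\mathcal X$ onto the functions in $C_0^{2+\alpha}(\overline\Sigma)$ that vanish on the bed. In this variable the derivative is $(\mathcal L,\mathcal B)$, where $\mathcal L$ is given by \eqref{eq_L} and
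\[
\mathcal B\dot Y=-\nabla Y\cdot\nabla\dot Y+(\lambda-P_y/Y_y)\dot Y .
\]
This problem is uniformly elliptic and uniformly oblique. As $|x|\to\infty$, its coefficients converge to those of
\[
\mathcal L_0=\Delta-\sigma(s)\partial_s+\lambda\sigma(s),\qquad\mathcal B_0=-\partial_s+\lambda .
\]
By \eqref{eq_phi}, the limiting problem has a positive strict supersolution. It is therefore invertible, by the maximum principle, the Schauder estimates and the method of continuity.

Every convex combination of $(\mathcal L,\mathcal B)$ and $(\mathcal L_0,\mathcal B_0)$ is elliptic and oblique, and has the same limit at infinity. A cutoff and the local Schauder estimates bound $\|\dot Y\|_{C^{2+\alpha}}$ by the norm of its image plus $\sup_{|x|\le R}|\dot Y|$, for some $R$. All of these operators are thus semi-Fredholm, and they have the index of $(\mathcal L_0,\mathcal B_0)$.
\end{proof}

When $Y_y>0$, the streamlines are graphs $y=h(x,Y)$, and \eqref{eq_model} becomes the height equation for $h$ on a fixed strip. We quote Theorem~1.1 and the small-amplitude theory of \cite{CWW}, specialized to a uniform flow at infinity. Part (d) is used only for Theorem~\ref{thm_D}.

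\begin{theorem}[Chen, Walsh and Wheeler]\label{thm_CWW}
There are $\lambda_*<\lambda_c$ and regular solitary waves $z_\lambda$, $\lambda_*<\lambda<\lambda_c$, with $Y_y>0$, such that the following hold.
\begin{enumerate}
\item The function $h-Y$ depends continuously on $\lambda$ in the uniform $C^{3+\alpha}$ norm, and tends to zero as $\lambda\to\lambda_c$. Moreover $\eta>0$, and $Y_x\ge0$ for $x\ge0$.
\item The linearization of the height equation at $z_\lambda$ is invertible on even functions that decay at infinity.
\item An even solitary wave with $\lambda_*<\lambda<\lambda_c$, $\eta>0$ and $h-Y$ sufficiently small in $C^{3+\alpha}$ equals $z_\lambda$.
\item The family extends to a continuous curve of regular solitary waves with $\lambda<\lambda_c$, $\eta>0$ and $Y_y>0$, along which $\inf Y_y\to0$.
\end{enumerate}
\end{theorem}

The waves $z_\lambda$ form a continuous arc in $\mathcal U$ that tends to $z_c=(0,0,\lambda_c)$. An element $\dot Y$ of the kernel of $(\mathcal L,\mathcal B)$ at $z_\lambda$ is smooth and decays with its derivatives. It yields the solution $\dot h=-\dot Y/Y_y$ of the linearized height equation, so it vanishes. By Lemma~\ref{lem_fredholm}, $\cF_{(w,\eta)}(z_\lambda)$ is invertible.

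\subsection{Invariance along the continuum}

\begin{proposition}[The Bernoulli inequality propagates]\label{prop_invariant}
The set $\cN$ is open and closed in the set of zeros of $\cF$ with $\zeta\not\equiv0$. It contains every $z_\lambda$.
\end{proposition}
\begin{proof}
The conditions \eqref{eq_N} are closed. To prove openness, fix $z\in\cN$ and let $\tilde z$ be a nearby zero of $\cF$. Choose $\lambda_1\in(\lambda,\lambda_c)$. Then choose $R$ so large that both parts of Lemma~\ref{lem_barrier} apply in $\{x>R\}$ to every $\tilde z$ near $z$.

\emph{Step 1: a barrier near the crest line.} By Lemma~\ref{lem_strict}(c), $\tilde Y_y\ge\mu/2$ in a fixed strip around $x=0$. There the operators of $\tilde z$ have the form
\[
(\rho q^2)^{-1}\mathcal A=\Delta+b\cdot\nabla+b_0,\qquad q^{-2}\mathcal R=\partial_n-b_1,
\]
with $|b|,|b_0|,|b_1|\le C$, $|n_1|\le C|x|$ and $n_2\ge\frac12$. The constant $C$ does not depend on $\tilde z$. Take $\psi=e^{Ny}\cos kx$ on $0\le x\le1/k$. Then
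\[
\frac{\mathcal R\psi}{q^2\psi}\ge\frac N2-3C,\qquad\frac{\mathcal A\psi}{\rho q^2\psi}\le N^2-k^2+C(N+2k+1).
\]
Fix $N>6C$, and then fix $k$ so large that $\psi$ is a barrier for Lemma~\ref{lem_comparison}(b).

\emph{Step 2: monotonicity.} The flattened function $Y_x$ depends continuously in $C^1$ on the wave, and it vanishes on the bed. By Lemma~\ref{lem_strict}(b), $\tilde Y_x\ge0$ for $1/k\le x\le R$ if $\tilde z$ is close to $z$. Lemma~\ref{lem_comparison}(b) extends this inequality to $0\le x\le1/k$ and to $x\ge R$. In particular, $\tilde Y_y$ is nondecreasing along the bed for $x>0$. Hence $0<\tilde Y_y\le1$ and $\tilde\Pi\ge0$ on the bed.

\emph{Step 3: the Bernoulli inequality.} The flattened function $\Pi$ also depends continuously in $C^1$ on the wave, and it vanishes on the surface. By Lemma~\ref{lem_strict}(d), $\tilde\Pi\ge0$ for $|x|\le R$ if $\tilde z$ is close to $z$. Lemma~\ref{lem_comparison}(a) extends this to $|x|\ge R$. So $\tilde z\in\cN$.

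\emph{Step 4: small waves.} The wave $z_\lambda$ is monotone, so $\Pi\ge0$ on the bed, as in Step 2. For $\lambda$ near $\lambda_c$, Lemma~\ref{lem_barrier}(a) applies with $G=\Omega$, and Lemma~\ref{lem_comparison}(a) gives $z_\lambda\in\cN$. The rest of the arc belongs to $\cN$ by connectedness.
\end{proof}

\subsection{Proof of the global theorem}\label{sec_cont}
Let $\cC$ be the component of $\cN$ that contains the arc $\{z_\lambda\}$. On $\cC$ the crest speed is continuous, lies in $(0,1)$, and has supremum $1$. So Theorem~\ref{thm_B} follows once we show that $\inf_\cC\mu=0$. We use the parity argument that underlies global implicit function theorems \cite{AY}.

Suppose that $\mu\ge2\mu_0>0$ on $\cC$. Fix $\lambda_1\in(\lambda_*,\lambda_c)$ and remove the beginning of the arc:
\[
\cN_1=\cN\setminus\{z_\lambda:\lambda_1<\lambda<\lambda_c\}.
\]

\emph{Step 1: a compact piece of the solution set.} The set $\cN_1\cap\{\mu\ge\mu_0\}$ is compact. Indeed, by Proposition~\ref{prop_limit}, a sequence in it has a subsequence that converges, with all derivatives, to a point of $\cN$ or to $z_c$. The limit cannot be $z_c$, by Theorem~\ref{thm_CWW}(c). It cannot lie on the removed arc, which is open in $\cF^{-1}(0)$ by the implicit function theorem.

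No connected subset of this compact set joins $z_{\lambda_1}$ to $\{\mu=\mu_0\}$. By Whyburn's lemma \cite{Whyburn}, there is a compact set $\mathcal K\ni z_{\lambda_1}$ that is open in $\cN_1$.

\emph{Step 2: a neighbourhood.} By the implicit function theorem, there are $\delta\in(0,\lambda_c-\lambda_1)$ and an open ball $B\subset\mathcal X$ around the $\mathcal X$-component of $z_{\lambda_1}$ with the following property. For small $e\in\mathcal Z$ and $|\lambda-\lambda_1|\le\delta$, the equation $\cF(\cdot,\lambda)=e$ has exactly one solution in $\overline B$, and it lies in $B$ and depends smoothly on $\lambda$. Put $Q=B\times(\lambda_1,\lambda_1+\delta)$.

By Lemma~\ref{lem_fredholm}, $\cF$ is Fredholm of index one near $\mathcal K$. Each point of $\mathcal K$ therefore has a closed neighbourhood on which $\cF$ is proper and has a closed, nowhere dense set of critical values \cite{Smale}. Finitely many of these neighbourhoods cover $\mathcal K$. Using also Proposition~\ref{prop_invariant}, we obtain an open set $\mathcal O\supset\mathcal K$ such that $\cF$ is proper on $\overline{\mathcal O}$, its regular values there are dense, and
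\[
\cF^{-1}(0)\cap\overline{\mathcal O}\subset\mathcal K\cup\{z_\lambda:\lambda_1<\lambda<\lambda_1+\delta/2\}.
\]

\emph{Step 3: parity.} Let $e$ be a small regular value. By properness, $\cF^{-1}(e)\cap\partial\mathcal O\subset Q$. For the same reason, $\cF^{-1}(e)\cap\overline{\mathcal O}$ meets $\partial Q$ only at the single solution in $B\times\{\lambda_1\}$. Hence $\big(\cF^{-1}(e)\cap\overline{\mathcal O}\big)\setminus Q$ is a compact one-dimensional manifold with exactly one boundary point. No such manifold exists. This proves Theorem~\ref{thm_B}. \qed

\medskip
Theorem~\ref{thm_C} now follows from Propositions~\ref{prop_limit}(c) and~\ref{prop_corner}. The absence of other stagnation points is Lemma~\ref{lem_strict}(b),(c).

\subsection{Unidirectional flow}\label{sec_uni}

\begin{proof}[Proof of Theorem~\ref{thm_D}]
Put $b=\frac12-\lambda\zeta=P+\frac12q^2$ and $E=u-b^2$. For a wave in $\cN$, Lemma~\ref{lem_strict}(a) gives $\mu^2/2\le b\le\frac12$. At infinity $E\to\frac34$. So the condition $E>0$ on $\overline\Omega$ is open in $\cC$, and it holds for small waves. We show that it is also closed.

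Suppose that $E\ge0$ and that $E$ vanishes at some point. On the surface $u\ge b>b^2$, and on the bed $u\ge1/(1+a)>\frac12$. So the point is interior. There $u=b^2$, $\nabla u=2b\nabla b$ and $\Delta E\ge0$.

Since $\nabla Y\cdot\nabla b=-\lambda(u-q^2)$, at this point
\[
P_y=b_y-\nabla Y\cdot\nabla u=-\lambda(1-u)+2\lambda b(u-q^2).
\]
Now $\Delta u=-\sigma'uP-\sigma P_y$ and $\Delta b=-\lambda\sigma P$. Hence
\[
\Delta E=-\sigma'uP+\lambda\sigma\big(1-u-2bu+2b(q^2+P)\big)-2\lambda^2|\nabla\zeta|^2 .
\]
We have $0\le P\le b\le\frac12$, $q^2+P\le2b$, and $|\nabla\zeta|\ge1-u\ge\frac34$. Using $\lambda>\frac12$ and \eqref{eq_weak}, we get
\[
\Delta E\le\tfrac18|\sigma'|+\tfrac74\lambda\sigma-\tfrac98\lambda^2\le\lambda^2\big(\tfrac12|\sigma'|+\tfrac72\sigma-\tfrac98\big)<0,
\]
a contradiction. Thus $E>0$ on all of $\cC$.

An extreme limit satisfies $u\ge b^2\ge q^4/4$, and $q>0$ away from its crest. Finally, the curve of Theorem~\ref{thm_CWW}(d) is a connected set of nontrivial zeros of $\cF$ that contains the small waves. By Proposition~\ref{prop_invariant} it lies in $\cC$. Along it, $\mu^4/4\le\inf u\to0$.
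\end{proof}

\section{Open problems}\label{sec_open}
\begin{enumerate}
\item \emph{Interior streamlines.} We expect that $u>0$ on $\cC$ for every stable density, but we have proved this only under \eqref{eq_weak}. In general, the curve of \cite{CWW} lies in $\cC$ and obeys Theorem~\ref{thm_A}. Our results do not exclude that it stops at a vertical tangent of an interior streamline while $\cC$ continues.
\item \emph{Layered densities.} The bounds for the speed, the amplitude and the slope do not involve derivatives of $\rho$. To treat discontinuous densities, one would still have to control the limiting interfaces.
\item \emph{Background shear.} With a shear current the vorticity is no longer a multiple of $\Pi$, so \eqref{eq_Pi} acquires a source term. It would be useful to identify the currents for which a Bernoulli inequality remains invariant.
\end{enumerate}

\end{document}
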